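\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\bd}{\partial}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[The relative Andrews--Curtis conjecture]{A counterexample to the relative Andrews--Curtis conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k\geq 1$, there are two simply connected finite $2$-complexes, each obtained from the same aspherical complex $L$ by attaching $k$ cells, which are simple homotopy equivalent rel $L$ but need exactly $k$ extra $2$-spheres to become related by a $3$-deformation rel $L$. This disproves the relative form of the generalized Andrews--Curtis conjecture. The group $\pi_1(L)$ is perfect and hyperbolic, and for $k\geq 2$ it fails the Andrews--Curtis conjecture in the sense of Borovik, Lubotzky and Myasnikov.
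\end{abstract}

\maketitle

\section{Introduction}

In \cite{Wall}, C.~T.~C.~Wall bounded the dimension of the cells needed to realize a simple homotopy equivalence by elementary moves. Let $K$ and $K'$ be finite connected $CW$-complexes with a common subcomplex $L$. An \emph{$n$-deformation rel $L$} from $K$ to $K'$ is a finite sequence of elementary expansions and collapses of dimension at most $n$, none of which removes a cell of $L$. Suppose that there is a simple homotopy equivalence $K\to K'$ restricting to the identity on $L$, and that the cells outside $L$ have dimension at most $n$. Wall's theorem provides an $(n+1)$-deformation rel $L$ whenever $n\geq 3$. For $n=2$ it provides only a $4$-deformation.

The \emph{relative Andrews--Curtis conjecture} asserts that a $3$-deformation rel $L$ exists when $n=2$ (see \cite[\S 4.1]{HM93} for the problem and its history). When $L$ is a point, this is the generalized Andrews--Curtis conjecture. When $K'$ is also a point, it is the stable form of the conjecture of \cite{AC} on balanced presentations of the trivial group (see \cite{Wright} for the translation).

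In this note we show that the relative conjecture is false, so that the hypothesis $n\geq 3$ cannot be removed from Wall's theorem. The failure can survive any prescribed number of stabilizations. We write $r(S^2)$ for a wedge of $r$ two-spheres.

\begin{thma}
For every $k\geq 1$, there exist a finite aspherical $2$-complex $L$ and simply connected complexes $K$ and $K'$, each obtained from $L$ by attaching $k$ cells of dimension two, such that
\begin{enumerate}
\item[(i)] there is a simple homotopy equivalence $K\to K'$ restricting to the identity on $L$;
\item[(ii)] there is a $3$-deformation rel $L$ from $K\vee r(S^2)$ to $K'\vee r(S^2)$ if and only if $r\geq k$.
\end{enumerate}
\end{thma}

Our starting point is Hambleton's treatment of the stable D2 problem \cite[\S 2]{Ham}, which builds on \cite{HK}. There the attaching maps of the $3$-cells are exchanged with spare $2$-spheres by elementary automorphisms. The spheres are then cancelled, using the action of elementary automorphisms on unimodular elements. We apply these two steps to the attaching maps of the $2$-cells. The exchange is a $3$-deformation, and the cancellation is a simple homotopy equivalence. This gives (i) and half of (ii).

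To cancel by a $3$-deformation, one would have to treat a tuple of normal generators of $\pi_1(L)$ as a non-abelian unimodular row. Over rings of continuous functions, the tautological row on a sphere shows that elementary operations do not suffice below the stable range \cite{Vas}. We transplant this row into a finitely presented group, and detect it by a degree which is unchanged by all $3$-deformations rel $L$.

\begin{remark}
Barmak \cite{Barmak} found presentations with simple homotopy equivalent complexes which are not Andrews--Curtis equivalent when no new generators may be added. In a $3$-deformation, any number of new generators may be added, and our invariant has to allow for this. In the positive direction, Hog-Angeloni and Metzler \cite{HM90} showed that simple homotopy equivalent $2$-complexes are related by a $3$-deformation after wedging on enough copies of the standard complex of $\bZ/2\times\bZ/4$. The failures of cancellation in \cite{Nich}, and the recent counterexamples to the D2 problem \cite{OpenAI}, \cite{BBMN}, concern homotopy types. The complexes in Theorem A have the same simple homotopy type rel $L$.
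\end{remark}

There is a parallel problem for tuples of normal generators of a group $G$. The \emph{Andrews--Curtis moves} replace an entry $g_i$ by $g_ig_j$ with $j\neq i$, by $g_i^{-1}$, or by a conjugate of $g_i$. Borovik, Lubotzky and Myasnikov \cite{BLM} proved that if $G$ is finite and $k\geq 2$, then two normally generating $k$-tuples are equivalent under these moves as soon as their images in $G/[G,G]$ are equivalent. The same statement for finitely generated groups is known as the generalized Andrews--Curtis conjecture in their sense. Guyot \cite{Guyot} proved it for soluble groups. For a perfect group it predicts a single equivalence class.

\begin{thmb}
For every $k\geq 2$, there is a perfect torsion-free hyperbolic group with two normally generating $k$-tuples which are not Andrews--Curtis equivalent. They remain inequivalent after appending $k-1$ trivial entries.
\end{thmb}

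\begin{remark}
The use of degrees of word maps on compact Lie groups goes back to Gerstenhaber and Rothaus \cite{GR}. Howie \cite{Howie} used families of representations parametrized by spheres to study normal generators, and Klyachko and Thom \cite{KT} used the mod $p$ cohomology of $PU(p)$ to solve equations over groups. Our invariant belongs to this circle of ideas.
\end{remark}

\begin{remark}
We do not settle the absolute conjectures, in which $L$ is a point. Section \ref{sec:related} explains why the obstruction is lost when the cells of $L$ are allowed to move.
\end{remark}

\section{Cancellation and the relative Andrews--Curtis problem}\label{sec:main}

All complexes are finite and connected, and each cell comes with an attaching map, given up to homeomorphism of the disc. An elementary collapse removes a cell together with a \emph{free face}, which is a cell $e$ of one lower dimension. The attaching map of the larger cell takes an open disc homeomorphically onto $e$ and otherwise misses $e$, and no other attaching map meets either cell. Changing the attaching map of a $2$-cell by a homotopy in the rest of a $2$-complex amounts to one expansion and one collapse of dimension three.

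Let $L$ be a $2$-complex with one vertex, and let $G=\pi_1(L)$. For a tuple $g$ of elements of $G$, let $K(g)$ be obtained from $L$ by attaching a $2$-cell along each entry. This complex is well defined up to $3$-deformation rel $L$, and an Andrews--Curtis move on $g$ changes it by such a deformation. Appending a trivial entry gives $K(g)\vee S^2$.

The first two lemmas adapt the exchange and cancellation arguments of \cite[\S 2]{Ham}.

\begin{lemma}\label{lem:exchange}
If the $k$-tuples $g$ and $h$ both normally generate $G$, then there is a $3$-deformation rel $L$ from $K(g)\vee k(S^2)$ to $K(h)\vee k(S^2)$.
\end{lemma}

\begin{proof}
The entries of $h$ are null-homotopic in $K(g)$, and those of $g$ are null-homotopic in $K(h)$. We may therefore pass from $(g,1,\dots,1)$ to $(g,h)$, and then to $(1,\dots,1,h)$.
\end{proof}

\begin{lemma}\label{lem:cancel}
If in addition $G$ is perfect and $k\geq 1$, then there is a simple homotopy equivalence $K(g)\to K(h)$ restricting to the identity on $L$.
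\end{lemma}

\begin{proof}
By Lemma \ref{lem:exchange}, it is enough to cancel one sphere at a time. So let $g$ and $h$ be normally generating tuples of length $l\geq 1$, and let
$$f\colon K(g)\vee S^2\to Q:=K(h)\vee S^2$$
be a homotopy equivalence which is the identity on $L$. Since $Q$ is simply connected and $H_1(L)=0$, we have an exact sequence
$$0\to H_2(L)\to \pi_2(Q)\to H_2(Q,L)\to 0.$$
Lift the basis of $H_2(Q,L)=\bZ^{l+1}$ given by the cells to $b_0,\dots,b_l\in\pi_2(Q)$, with $b_0$ the wedge sphere.

Let $c\in H_2(L)+\sum_{i\neq j}\bZ b_i$. Pinch a sphere off the $j$-th cell and map it to $Q$ by $c$. This defines a self-map of $Q$ which is the identity on $L$. It induces the elementary automorphism $b_j\mapsto b_j+c$, fixing $H_2(L)$ and the other $b_i$, so it is a homotopy equivalence.

The image of the wedge sphere under $f$ projects to a primitive vector in $\bZ^{l+1}$, and $l+1\geq 2$. By the Euclidean algorithm, a product of these elementary automorphisms carries it into $b_0+H_2(L)$, and one more carries it to $b_0$. After this correction, $f$ extends to a homotopy equivalence between the complexes obtained by attaching $3$-cells along the two wedge spheres. These collapse to $K(g)$ and $K(h)$. The resulting equivalence is simple, because the Whitehead group of the trivial group is zero.
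\end{proof}

We now construct the group. Fix $k\geq 1$ and put $d=k-1$. From here on, cohomology has coefficients in $\bZ/2$. Let $\lambda_1$ and $\lambda_2$ be the tautological line bundles from the two factors of
$$B=\bR P^{2d}\times\bR P^{d},$$
with first Stiefel--Whitney classes $x_1$ and $x_2$. The Euclidean bundle $V=\lambda_1\oplus\lambda_2\oplus(\lambda_1\otimes\lambda_2)$ is orientable, and we fix an orientation. Since $x_2^{d+1}=0$, we have
\begin{equation}\label{eq:euler}
w_3(V)^d=\big(x_1x_2(x_1+x_2)\big)^d=x_1^{2d}x_2^d\neq 0.
\end{equation}
For $k=1$, the base $B$ is a point and $V=\bR^3$.

Let $\cS\to B$ be the bundle of groups with fibres $SO(V_b)$. Let $\exp\colon V\to\cS$ send $v$ to the rotation about $v$ through the angle $|v|$. Let $W$ be the unit disc bundle of $V^{\oplus k}$, and let $X=\bd W$. A \emph{vector field} will mean a continuous map $\xi\colon X\to V$ over $B$.

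The continuous maps $X\to\cS$ over $B$ form a group under pointwise multiplication. Let $\cG$ be the subgroup generated by the elements $\exp\xi$, where $\xi$ is a vector field. It contains every map which is uniformly close to $1$. Vector fields extend over $W$, so every element of $\cG$ extends to a map $W\to\cS$ over $B$. For a finite partition of unity $\{\psi_\alpha\}$ on $X$ and any $n\geq 1$, we have
\begin{equation}\label{eq:fragment}
\exp\xi=\prod_\alpha\exp(\psi_\alpha\xi/n)^n.
\end{equation}

A tuple in $\cG$ is \emph{nowhere trivial} if at each point of $X$ at least one entry differs from $1$. Since $3k>\dim B$, the bundle $V^{\oplus k}$ has a section $\nu=(\nu_1,\dots,\nu_k)$ of unit length. We define two nowhere trivial $k$-tuples $g$ and $h$ in $\cG$ by
\begin{equation}\label{eq:tuples}
g_i(b,v_1,\dots,v_k)=\exp v_i,\qquad h_i(b,v_1,\dots,v_k)=\exp\nu_i(b).
\end{equation}

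\begin{lemma}\label{lem:normal}
Every nowhere trivial tuple normally generates $\cG$.
\end{lemma}

\begin{proof}
Fix $p\in X$, and an entry $f$ with $f(p)\neq 1$. An oriented orthonormal frame near $p$ identifies the fibres of $\cS$ with $SO(3)$. Put $\gamma=f(p)$, and choose $\beta\in SO(3)$ which does not preserve the axis of $\gamma$. By cutting off a constant vector field, we may regard $\beta$ as the value near $p$ of an element of $\cG$.

For $\delta\in SO(3)$, consider the map
$$\mu_\delta\colon SO(3)^2\to SO(3),\qquad \mu_\delta(c,c')=[c,\delta]\,\beta\,[c',\delta]\,\beta^{-1},$$
where $[c,\delta]=c\delta c^{-1}\delta^{-1}$. We have $\mu_\delta(1,1)=1$ for all $\delta$. The derivative of $\mu_\gamma$ at $(1,1)$ is $(v,v')\mapsto(1-\gamma)v+\beta(1-\gamma)v'$. Its image is the sum of two distinct planes in $\bR^3$, so it is onto.

Restrict to a $3$-dimensional submanifold through $(1,1)$ on which this derivative is bijective, and apply the implicit function theorem. For $\delta$ near $\gamma$ and $z$ near $1$, we obtain a solution $(c,c')$ of $\mu_\delta(c,c')=z$ which is continuous in $(\delta,z)$ and equals $(1,1)$ when $z=1$.

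Now let $\xi$ be a small vector field supported in a small neighbourhood of $p$. Substitute $\delta=f$ and $z=\exp\xi$, and extend $c$ and $c'$ by $1$ outside the neighbourhood. They are uniformly close to $1$, so they belong to $\cG$. Hence $\exp\xi$ lies in the normal closure of $f$. Finitely many such neighbourhoods cover $X$, and the result follows from \eqref{eq:fragment}.
\end{proof}

To pass to a finitely generated subgroup, we must make sure that the conjugating elements also lie in the normal closures. We do this by bending copies of the icosahedral group.

\begin{lemma}\label{lem:fg}
There is a finitely generated perfect subgroup $H\subset\cG$ which contains the entries of $g$ and $h$, and is normally generated by each of these two tuples.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many open sets $O_\alpha$, and choose an oriented orthonormal frame $e_1,e_2,e_3$ over a neighbourhood of the closure of each. An \emph{axial element} is one of the form $\exp(fe_i)$, where $f$ is a continuous real function supported in some $O_\alpha$. The map
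$$(\theta_1,\theta_2,\theta_3)\mapsto\exp(\theta_1e_1)\exp(\theta_2e_2)\exp(\theta_3e_3)$$
gives local coordinates on $SO(3)$ at $1$. Together with \eqref{eq:fragment}, this shows that the axial elements generate $\cG$.

Let $A\cong A_5$ be an icosahedral subgroup of $SO(3)$ containing the half-turns $a_1,a_2,a_3$ about the coordinate axes. For each $\alpha$, extend the elements of $A$, regarded as constant maps on $O_\alpha$, to elements of $\cG$. These extensions generate a subgroup $P_\alpha$, and restriction to $O_\alpha$ is a surjection $P_\alpha\to A$.

Call a subgroup of $\cG$ \emph{special} if it is generated by all the $P_\alpha$ and finitely many conjugates $\tau P_\alpha\tau^{-1}$, where $\tau$ is an axial element for the same $O_\alpha$. Special subgroups are finitely generated, and have the following properties.
\begin{enumerate}
\item[(a)] A special subgroup is normally generated by the $P_\alpha$.
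\item[(b)] Every finite subset of $\cG$ lies in $[H,H]$ for some special subgroup $H$.
\end{enumerate}

To prove these, let $\tau=\exp(fe_i)$ with $f$ supported in $O_\alpha$. The elements of $P_\alpha$ which restrict to $1$ or $a_i$ commute with $\tau$. They normally generate $P_\alpha$, because $A$ is simple. Thus $\tau P_\alpha\tau^{-1}$ is normally generated by its intersection with $P_\alpha$, which proves (a).

Since $A$ is perfect, some $\sigma\in[P_\alpha,P_\alpha]$ restricts to a half-turn $a_j$ with $j\neq i$. Conjugation by $\sigma$ inverts $\tau$, so
$$\exp(2fe_i)=(\tau\sigma\tau^{-1})\,\sigma^{-1}.$$
This element lies in $[H,H]$ for every special $H$ containing $\tau P_\alpha\tau^{-1}$. Every axial element has this form, and (b) follows.

By Lemma \ref{lem:normal}, each of the finitely many generators of the groups $P_\alpha$ is a product of conjugates of the $g_i^{\pm1}$, and also a product of conjugates of the $h_i^{\pm1}$. Apply (b) to the finite set consisting of these generators, the entries of $g$ and $h$, and all the conjugating elements used. In the resulting group $H$, the commutator subgroup and the normal closures of $g$ and of $h$ each contain every $P_\alpha$. By (a), all three are equal to $H$.
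\end{proof}

The next step is a small cancellation argument in the style of Rips \cite{Rips}. We use the standard fact that a finite $C'(1/6)$ presentation without proper powers has an aspherical presentation complex and defines a torsion-free hyperbolic group \cite{Lyndon}, \cite{Gromov}.

\begin{lemma}\label{lem:cover}
There exist an aspherical $2$-complex $L$ with one vertex, whose fundamental group $G$ is perfect, torsion-free and hyperbolic, and a surjection $\rho\colon G\to H$, such that $g$ and $h$ lift to normally generating $k$-tuples $\tilde g$ and $\tilde h$ in $G$.
\end{lemma}

\begin{proof}
Let $F_0$ be a finitely generated free group mapping onto $H$. Lift $g$ and $h$ to $F_0$, and let $N_1$ and $N_2$ be the normal closures of the two lifted tuples. From the $j$-th tuple, choose an entry $\gamma_j$ with non-trivial image in $H$. Put $F=F_0*\langle u\rangle$, and send $u$ to $1\in H$.

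Since $H$ is perfect, each $[N_j,N_j]$ maps onto $H$. For every basis element $s$ of $F$ and $j=1,2$, choose $w_{sj}\in[N_j,N_j]$ with the same image as $s$, taking $w_{uj}=1$. For a large integer $M$, choose pairwise disjoint sets $T_{sj}$, each consisting of $100$ even integers in $(M,2M]$. Let $G$ be the quotient of $F$ by the relators
$$R_{sj}=s^{-1}w_{sj}\prod_{t\in T_{sj}}u^t\gamma_ju^{-t}\gamma_j^{-1},$$
where the product is taken in increasing order. Let $L$ be the presentation complex. The relators map to $1$ in $H$. They show that $G$ is perfect, and that each lifted tuple normally generates $G$.

After cyclic reduction, $R_{sj}$ alternates between $200$ powers of $u$ and $200$ non-trivial words in $F_0$. Indeed, the latter are $\gamma_j^{\pm1}$ and, for $s\neq u$, the word $\gamma_j^{-1}s^{-1}w_{sj}$, which has non-trivial image in $H$. These words do not depend on $M$, so we may assume that their lengths are at most $M$. If $T_{sj}=\{t_1<\dots<t_{100}\}$, then the powers of $u$ have lengths
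$$t_1,\,t_1,\,t_2,\,t_2,\,\dots,\,t_{100},\,t_{100},$$
except that the first length is $t_1-1$ when $s=u$.

Among any three consecutive lengths, two adjacent ones differ. An ordered pair of distinct adjacent lengths occurs only once in all the cyclic words $R_{sj}^{\pm1}$. It follows that no relator is a proper power, and that a piece cannot contain three of the powers of $u$ together with their neighbouring letters. A piece therefore meets at most four powers of $u$ and five words in $F_0$, and has length at most $13M$. Every relator has length at least $200M$, so the presentation satisfies $C'(1/6)$.
\end{proof}

We turn to the invariant. Let $\cS^q$ denote the $q$-fold fibre product of $\cS$ over $B$. Its identity section is a submanifold of codimension $3q$, with Thom class
$$U_q\in H^{3q}(\cS^q,\cS^q\smallsetminus B).$$
For $m\geq 0$, put
$$Y_m=W\times_B\cS^m,\qquad q=d+k+m.$$
Then $Y_m$ is a compact connected manifold of dimension $3q$, with boundary $X\times_B\cS^m$. A map $\Phi\colon Y_m\to\cS^q$ over $B$ is \emph{admissible} if $\Phi(\bd Y_m)$ misses the identity section. In this case we define
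$$\deg\Phi=\langle\Phi^*U_q,[Y_m,\bd Y_m]\rangle\in\bZ/2.$$

\begin{lemma}\label{lem:degree}
Let $\Phi\colon Y_m\to\cS^q$ be admissible. Each of the following maps $\Phi'$ is admissible, and has the same degree as $\Phi$:
\begin{enumerate}
\item[(i)] any map $Y_m\to\cS^q$ over $B$ which agrees with $\Phi$ on $\bd Y_m$;
\item[(ii)] the map defined by $\Theta(y,\Phi(y))=(y,\Phi'(y))$, where $\Theta$ is a homeomorphism of $Y_m\times_B\cS^q$ over $Y_m$ preserving the identity section;
\item[(iii)] the map $\Phi\times\id\colon Y_{m+1}\to\cS^{q+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Admissibility is clear in each case. For (i), let $Z$ be the double of $Y_m$. The two maps glue to give $\Psi\colon Z\to\cS^q$, and
$$\deg\Phi+\deg\Phi'=\langle\Psi^*U_q,[Z]\rangle,$$
where $U_q$ is now regarded as an absolute class.

The conjugation action of $SO(3)$ on itself lifts to $SU(2)$, so $\cS$ has a double cover which is non-trivial on each fibre. The rings $H^*(SO(3))$ and $H^*(B)$ are generated in degree one. By the Leray--Hirsch theorem, so is $H^*(\cS^q)$. Hence $\Psi^*U_q$ is a polynomial in classes from $H^1(Z)$.

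The projection $Z\to\cS^m$ is a bundle with simply connected fibre $S^{3k}$, so all these classes are pulled back from $\cS^m$. Since $\dim\cS^m=3(d+m)<3q$, we conclude that $\Psi^*U_q=0$.

For (ii), consider the cohomology of $Y_m\times_B\cS^q$ relative to the complement of the identity section. By the Thom isomorphism, it is $H^0(Y_m)=\bZ/2$ in degree $3q$, generated by the pull-back of $U_q$. This generator is necessarily fixed by $\Theta$.

For (iii), we have $U_{q+1}=U_q\smile U_1$, and the last factor pulls back to the class dual to the submanifold $Y_m\subset Y_{m+1}$.
\end{proof}

Let $L$ and $\rho$ be as in Lemma \ref{lem:cover}, and let $F=\pi_1(L^1)$ be the fundamental group of the $1$-skeleton. Extend the image under $\rho$ of each basis element of $F$ from $X$ to $W$. For every $w\in W$ over $b\in B$, we obtain a homomorphism $\rho_w\colon F\to SO(V_b)$. When $w\in X$, it factors through $G$, and it is non-trivial because $g$ is nowhere trivial.

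Let $J$ be any simply connected $2$-complex containing $L$, with
$$\chi(J)-\chi(L)=d+k.$$
Then $\pi_1(J^1)$ is the free product of $F$ and a free group of some rank $m$, and $J$ has $q=d+k+m$ two-cells outside $L$. Let $Y(J)$ be the space of pairs $(w,\varphi)$, where $w\in W$ lies over $b$, and $\varphi\colon\pi_1(J^1)\to SO(V_b)$ is a homomorphism extending $\rho_w$. A choice of basis for the complementary free factor identifies $Y(J)$ with $Y_m$.

Represent the attaching map of each $2$-cell $e$ outside $L$ by an element $z_e\in\pi_1(J^1)$, and define
$$\Phi_J\colon Y(J)\to\cS^q,\qquad \Phi_J(w,\varphi)=(\varphi(z_e))_e.$$
If $w\in X$ and all $\varphi(z_e)=1$, then $\varphi$ factors through $\pi_1(J)=1$. This is impossible, as $\rho_w$ is non-trivial. So $\Phi_J$ is admissible, and we set
$$\deg(J,L)=\deg\Phi_J.$$
By Lemma \ref{lem:degree}(ii), the value is unchanged if the $z_e$ are conjugated, inverted or reordered.

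\begin{proposition}\label{prop:invariant}
If $J$ and $J'$ are related by a $3$-deformation rel $L$, then $\deg(J,L)=\deg(J',L)$.
\end{proposition}

\begin{proof}
An expansion of dimension one changes neither $\pi_1(J^1)$ nor $\Phi_J$. In an expansion of dimension two, the new $2$-cell $e$ runs once over the new edge, so $\pi_1(J^1)$ is replaced by $\pi_1(J^1)*\langle z_e\rangle$. This replaces $\Phi_J$ by $\Phi_J\times\id$, and Lemma \ref{lem:degree}(iii) applies.

In a general $3$-deformation, postpone the collapses until all the expansions have been performed. We obtain a $3$-complex $Q$ which collapses rel $L$ onto both $J$ and $J'$. In each of these two sequences, the collapses of dimension three may be performed first. By the previous paragraph, we may therefore assume that both sequences consist entirely of collapses of dimension three. Then $Q$, $J$ and $J'$ have the same $1$-skeleton, and $Y(J)=Y(J')=:Y$. Let $E$ be the set of $2$-cells of $Q$ outside $L$.

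Choose a small disc inside each $2$-cell of $Q$. Deform the attaching map of each $3$-cell so that the preimages of these discs are finite unions of discs, each mapped homeomorphically. This is done separately over each $2$-cell, and we make no change over a $2$-cell whose preimage is empty or is a single open disc mapped homeomorphically. Reading off the discs for the $l$-th $3$-cell gives an identity
$$\prod_i c_i\,z_{e(i)}^{\pm1}\,c_i^{-1}=1\quad\text{in }\pi_1(Q^1),$$
with one factor for each disc. Delete the factors belonging to $2$-cells of $L$, and replace each remaining $z_e$ by a variable $y_e$. Call the resulting word $\omega_l$.

At a point $(w,\varphi)\in Y$, we evaluate the coefficients $c_i$ using $\varphi$. The equations $\omega_l=1$ then define a subspace
$$N\subset Y\times_B\cS^E$$
containing the identity section. Over $\bd Y$ the deleted factors are trivial, so there $N$ also contains the section $y_e=\varphi(z_e)$.

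Number the $3$-cells $1,\dots,n$ in the order in which they are collapsed on the way to $J$, and let $e_1,\dots,e_n\in E$ be the free faces. The word $\omega_l$ contains $y_{e_l}$ exactly once, and does not contain $y_{e_1},\dots,y_{e_{l-1}}$. We can thus solve the equations uniquely and continuously for $y_{e_n},\dots,y_{e_1}$ in turn. Hence the projection of $N$ to the coordinates indexed by the $2$-cells of $J$ outside $L$ is a homeomorphism $N\to Y\times_B\cS^q$. The same argument, with the same words $\omega_l$ in another order, applies to $J'$.

Comparing the two projections gives a homeomorphism $\Theta$ of $Y\times_B\cS^q$ over $Y$. It preserves the identity section, and over $\bd Y$ it carries $\Phi_J$ to $\Phi_{J'}$. The degrees are equal by parts (ii) and (i) of Lemma \ref{lem:degree}.
\end{proof}

\begin{proof}[The proof of Theorem A]
Take $L$ from Lemma \ref{lem:cover}, and put $K=K(\tilde g)$ and $K'=K(\tilde h)$. Both complexes are simply connected. Lemma \ref{lem:cancel} gives (i), and Lemma \ref{lem:exchange} gives a $3$-deformation for every $r\geq k$.

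A $3$-deformation for some $r<k$ would give one for $r=d$, by wedging on further spheres. It is therefore enough to show that
$$\deg(K\vee d(S^2),L)=1\quad\text{and}\quad\deg(K'\vee d(S^2),L)=0.$$
In both cases $m=0$ and $Y_0=W$. By Lemma \ref{lem:degree}(i), we may compute with any extension of the boundary values \eqref{eq:tuples}.

For $K'$, use the map
$$(b,v)\mapsto(\exp\nu_1(b),\dots,\exp\nu_k(b),1,\dots,1).$$
It misses the identity section on all of $W$, so its degree is zero.

For $K$, use the map
$$(b,v)\mapsto(\exp v_1,\dots,\exp v_k,1,\dots,1).$$
The exponential map identifies the unit disc bundle of $V$ with a tubular neighbourhood of the identity section of $\cS$. Thus the first $k$ coordinates pull $U_k$ back to the Thom class of $(W,X)$, and each of the last $d$ coordinates pulls $U_1$ back to the Euler class $w_3(V)$. The degree is $\langle w_3(V)^d,[B]\rangle$, which is $1$ by \eqref{eq:euler}. Proposition \ref{prop:invariant} completes the proof.
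\end{proof}

\begin{proof}[The proof of Theorem B]
Take $G$, $\tilde g$ and $\tilde h$ from Lemma \ref{lem:cover}. Suppose that the tuples are Andrews--Curtis equivalent after appending $r$ trivial entries. Then there is a $3$-deformation rel $L$ from $K\vee r(S^2)$ to $K'\vee r(S^2)$, and so $r\geq k$ by Theorem A.
\end{proof}

\section{The Wiegold problem and the absolute conjecture}\label{sec:related}

The \emph{weight} of a group is the least number of elements which normally generate it. Wiegold asked whether a finitely generated perfect group can have weight greater than one \cite[Problem 5.52]{Kourovka}. Chen and Lodha \cite{CL} showed that it can, using free products of left-orderable groups. The groups above give a different proof, in which the weight can be prescribed.

\begin{proposition}
The perfect hyperbolic group $G$ of Lemma \ref{lem:cover} has weight exactly $k$.
\end{proposition}

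\begin{proof}
The tuple $\tilde g$ shows that the weight is at most $k$. Suppose that $d=k-1$ elements normally generate $G$. Since $\rho_w$ is non-trivial for every $w\in X$, their images in $\cG$ form a nowhere trivial tuple. This is a map $X\to\cS^d$ missing the identity section, so it pulls $U_d$ back to zero.

On the other hand, every element of $\cG$ is homotopic over $B$ to the constant map $1$. The pull-back of $U_d$ is therefore the image of $w_3(V)^d$ in $H^{3d}(X)$. This class is non-zero by \eqref{eq:euler}, because $X\to B$ has the section $\nu$. We have a contradiction.
\end{proof}

Finally, our invariant depends on keeping $L$ fixed. Put
$$L_1=L\vee k(S^2),\qquad K_1=K\vee k(S^2),\qquad K_1'=K'\vee k(S^2).$$
The definition of the degree and the proof of Proposition \ref{prop:invariant} apply unchanged to $L_1$, which has the same $1$-skeleton and fundamental group as $L$. Hence there is no $3$-deformation rel $L_1$ from $K_1$ to $K_1'$. Yet Lemma \ref{lem:exchange} gives a $3$-deformation between them once the spheres of $L_1$ are allowed to move. So two $2$-complexes can be related by a $3$-deformation, and be simple homotopy equivalent rel a subcomplex, without being related by a $3$-deformation rel that subcomplex.

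For the same reason, Theorem A does not give a counterexample when $L$ is a point. It also does not cover the case $K'=L$, in which the inclusion $L\subset K$ is itself a simple homotopy equivalence.

\end{document}
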